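# Tensor isomorphism and polynomial equivalence over ℂ are in AM ∩ coAM

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over finite fields, tensor isomorphism and polynomial equivalence lie in NP ∩ coAM. Over ℂ, the best known upper bounds were the counting hierarchy and, under the Generalized Riemann Hypothesis (GRH), the class AM. We prove unconditionally that both problems lie in AM ∩ coAM over ℂ, even for polynomials given by circuits of polynomial degree. The same holds for isomorphism of complex algebras and local unitary equivalence of quantum states. Hence none of these problems is NP-hard unless the polynomial hierarchy collapses. We also place orbit closure intersection for tensors in AM without GRH.

## 1. Introduction

Let $V=V_1\oplus\dots\oplus V_b$ be a coordinate space of dimension $n$, divided into blocks, and let $G=\prod_i \mathrm{GL}(V_i)$. The group $G$ acts on tuples of polynomials on $V$ by $(f\circ g)(v)=f(gv)$.

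> **Orbit Equality.** Given the block sizes and two tuples $f,y$ of polynomials, decide whether $y=f\circ g$ for some $g\in G(\mathbb C)$.

The polynomials are given by arithmetic circuits of formal degree at most $d$, with $d\ge2$ in unary. Constants lie in a number field $\mathbb Q(\alpha)$, where $\alpha$ is an algebraic integer whose minimal polynomial is given densely in the input. Complexity is measured in the Turing model.

For a trilinear form on three blocks, this is Tensor Isomorphism, the complete problem for the class TI of Grochow and Qiao [GQ].

### Previous results

For equivalence over a finite field, the explicitly given problems are in NP ∩ coAM, by the protocol used for graph isomorphism [GS, AS, GQ].

Over ℂ, the known bounds come from treating the problem as a general polynomial system:

- It is in AM assuming GRH, by Koiran [Ko].
- It is in the counting hierarchy, by Andrews, Garg and Schost [AGS]. This was refined to $\mathrm{BPP}^{\mathrm C_2\mathrm P}$ in [ER].

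The orthogonal and unitary versions reduce to the complex problem [CGQTZ, LW]. Recent accounts of the status are [CEMQ, Table 1] and [Hu, §1.2].

To my knowledge, it was open whether complex tensor isomorphism lies unconditionally in the polynomial hierarchy. It was also open whether it lies in coAM, even under GRH. The related problem of orbit closure containment is NP-hard [BILPS].

### New results

**Theorem 1.** Orbit Equality is in AM ∩ coAM.

A *tensor representation* of $G$ is a direct sum of tensor products of the $V_i$ and their duals. Its elements are given by listing all coordinates.

**Corollary 2.** The following problems are in AM ∩ coAM. None is NP-hard unless the polynomial hierarchy collapses to AM.

1. Equivalence over ℂ of polynomials, presented as above.
2. Orbit equality over ℂ in tensor representations. This includes tensor isomorphism and isomorphism of finite-dimensional algebras.
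3. Unitary equivalence of tensors with entries in $\mathbb Q(i)$, and real orthogonal equivalence of tensors with rational entries.

**Theorem 3.** Deciding whether two points of a tensor representation have intersecting orbit closures over ℂ is in AM. In particular, the class TOCI of Lysikov and Walter [LW] is contained in AM.

For Theorem 3, too, the previous bounds were AM under GRH and the counting hierarchy.

### Method

We start from the method of Rojas [Ro, §§2, 4], which develops Koiran's. Height bounds show that a random prime of polynomial length preserves solvability, and one then counts approximately modulo primes. GRH enters there to find primes modulo which a solution is *rational*.

We keep the first step but work with every good prime. The obstacle is that an equivalence between two tuples over $k=\mathbb F_q$ may exist only over a very large extension of $k$. We certify such an equivalence without writing it down. The certificate is a linear differential equation over $k(t)$ of polynomial degree that transports one tuple to the other. Its existence follows from a point count on a Hurwitz space.

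Consequently *every* $k$-point of a geometric orbit has a short certificate. Approximate counting then distinguishes one orbit from two.

Several ingredients adapt known ideas. Section 3 uses Fried's Harbater–Mumford components [Fr] and the counting method of Ellenberg, Venkatesh and Westerland [EVW]. Lemma 5 is a quantitative form of a lemma of Borel and Serre [BS]; compare [LA]. Lemma 8 is a characteristic-$p$ form of Mather's lemma [Ma]. Joining points over a large finite field by rational curves is in the spirit of Kollár and Szabó [KS].

## 2. Notation and quoted results

Let $k=\mathbb F_q$ have characteristic $p$, and let $F$ raise coefficients to the $q$-th power. Algebraic groups are identified with their $\bar k$-points. For a tuple $f$ over $k$, let $O(f)=f\circ G$, and let $O(f)(k)$ be the set of its members with coefficients in $k$. For a matrix $B$, put
$$(\delta_Bf)(v)=\nabla f(v)\cdot Bv,$$
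applied to each entry of the tuple.

Besides Riemann–Roch, the Weil–Deligne bounds and basic algebraic group theory, we use the following results.

**(A) Heights** [Ko; KPS; Ro, Theorems 4(a), 5, 7]. For a system of quadratic equations over ℤ of bit size $\ell$, there is an integer $a\ge1$ with $\log a\le 2^{\mathrm{poly}(\ell)}$ and the following properties. If the system has no complex solution, then $a$ lies in the ideal it generates over ℤ. Otherwise it has a solution over $\overline{\mathbb Z}[1/a]$, where $\overline{\mathbb Z}$ is the ring of algebraic integers.

**(B) Degrees** [He]. A subset of $\mathbb A^M$ defined by polynomials of degree at most $D$ has at most $D^M$ irreducible components. The closure of the image of a polynomial map of degree at most $D$ on $\mathbb A^M$ is the zero set of polynomials of degree at most $D^M$. If $p>D^M$, the dimension of this image equals the generic rank of the Jacobian [BMS].

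**(C) Lang's theorem** [La]. If $A$ is a connected linear algebraic group over $k$, the maps $u\mapsto F(u)u^{-1}$ and $u\mapsto u^{-1}F(u)$ are onto $A$. Consequently, the fixed vectors of a bijective $F$-semilinear map on a finite-dimensional $\bar k$-space form a $k$-structure on it. Also, by [No, Lemma 3.5],
$$(q-1)^{\dim A}\le |A(k)|\le(q+1)^{\dim A}.$$

**(D) Hurwitz schemes** [RW; LWZ, §11]. Let $\Gamma$ be a finite group. Let $\mathrm{Conf}_j$ be the scheme over $\mathbb Z[1/|\Gamma|]$ of monic squarefree polynomials of degree $j$. There is a finite étale cover $\mathrm{Hur}\to\mathrm{Conf}_j$ whose points over an algebraically closed field $\Omega$ are the isomorphism classes of triples $(L,\sigma,w)$, where:

- $L/\Omega(t)$ is a Galois field extension with exactly $j$ branch points, all finite;
- $\sigma:\Gamma\to\mathrm{Gal}(L/\Omega(t))$ is an isomorphism, written $\gamma\mapsto\sigma_\gamma$;
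- $w$ is a place above $\infty$.

This description is compatible with automorphisms of $\Omega$. The group $\mathrm{Aut}(\Gamma)$ acts on $\mathrm{Hur}$ by changing $\sigma$.

Over ℂ, the fibre is the set of $j$-tuples of nontrivial elements that generate $\Gamma$ and have product 1. The entries are inertia generators. The $i$-th half twist $\beta_i$ acts by
$$(\gamma_i,\gamma_{i+1})\mapsto(\gamma_i\gamma_{i+1}\gamma_i^{-1},\gamma_i).$$

**(E) Cohomology** [EVW, Proposition 2.5 and §7]. Let $Y$ be an open and closed subscheme of $\mathrm{Hur}$. Let $p\nmid|\Gamma|$, and let $\nu>j$ be a prime different from $p$. Then $Y_{\bar k}$ and $Y(\mathbb C)$ have the same Betti numbers with $\mathbb F_\nu$-coefficients, and their sum is at most $(2|\Gamma|)^j$.

**(F) Protocols.** Public-coin protocols with a constant number of rounds define AM [BM]. Let $S$ be a set of polynomial-length strings whose members have efficiently verifiable certificates, and let $M$ be a given integer. Such a protocol can accept with high probability when $|S|\ge1.8M$ and reject with high probability when $|S|\le1.1M$ [GS]. Randomized verification of certificates costs one further round.

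## 3. Covers with few branch points

The point of the next proposition is that both $r$ and $\log q$ can be polynomial in $\log|\Gamma|$.

**Proposition 4.** Let $\Gamma$ be a finite group generated by a conjugacy class $c$ of involutions. Let $\theta\in\mathrm{Aut}(\Gamma)$ preserve $c$, and let $\eta\in\Gamma$. Suppose that $r$ is an integer and
$$r\ge2\log_2|\Gamma|,\qquad p\nmid|\Gamma|,\qquad q>(2|\Gamma|)^{4r}.$$
Then there are a Galois extension $L/\bar k(t)$ with group $\Gamma$ and a field automorphism $\Phi$ of $L$ such that:

1. There are exactly $2r$ branch points. Each has ramification index 2, and none is $0$, $1$ or $\infty$.
2. $\Phi$ extends $F$, fixes $t$, and satisfies $\Phi\sigma_\gamma\Phi^{-1}=\sigma_{\theta(\gamma)}$.
3. $\Phi$ fixes a place $w_0$ above $0$, and $\sigma_\eta\Phi$ fixes a place $w_1$ above $1$.

*Proof.* Use (D) with $j=2r$. Call a tuple *doubled* if it has the form $(\tau_1,\tau_1,\dots,\tau_r,\tau_r)$, where the $\tau_i\in c$ generate $\Gamma$.

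**Step 1: the doubled tuples lie in one braid orbit.** For an involution $\tau$, two half twists give each of the moves
$$(\tau,\tau,\gamma)\to(\gamma,\tau,\tau),\qquad
(\gamma,\tau,\tau)\to(\gamma\tau\gamma^{-1},\gamma\tau\gamma^{-1},\gamma).$$
So pairs can be permuted, and any pair can be conjugated by any element of the group generated by the other pairs. If the other pairs generate $\Gamma$, the given pair can therefore be replaced by any pair from $c$.

Put $l=\lfloor\log_2|\Gamma|\rfloor$. Every generating set contains a generating subset of size at most $l$. Fix generators $\alpha_1,\dots,\alpha_l\in c$, allowing repetition.

Given a doubled tuple, move $l$ pairs that generate $\Gamma$ to the end. Since $r\ge2l$, we can replace the first $l$ pairs by the pairs $(\alpha_i,\alpha_i)$. We can then replace every remaining pair by $(\alpha_1,\alpha_1)$. Thus doubled tuples exist, and all lie on one component $Y_{\mathbb C}$ of $\mathrm{Hur}_{\mathbb C}$.

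**Step 2: this component is defined over ℚ.** Consider
$$P_\varepsilon(t)=\prod_{i=1}^r\big((t-i)^2-\varepsilon\big)\in\mathrm{Conf}_{2r}\big(\mathbb Q((\varepsilon))\big).$$
A small loop around $\varepsilon=0$ has monodromy $\beta_1\beta_3\cdots\beta_{2r-1}$. This braid fixes a tuple exactly when $\gamma_{2i-1}=\gamma_{2i}$ for every $i$.

Hence a component with inertia in $c$ contains a doubled tuple if and only if it has a $\mathbb C((\varepsilon))$-point above $P_\varepsilon$. This last property is preserved by $\mathrm{Aut}(\mathbb C)$. So is the property of having inertia in $c$, because a group of order 2 has a unique generator. By Step 1, $Y_{\mathbb C}$ is stable under $\mathrm{Aut}(\mathbb C)$, so it descends to ℚ.

The scheme $\mathrm{Hur}$ is smooth over $\mathbb Z[1/|\Gamma|]$, hence normal. The closure $Y$ of our component is therefore open and closed. It is stable under $\theta$, which permutes the doubled tuples.

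**Step 3: a twisted rational point.** Let $Y'$ be the twist of $Y_k$ whose $k$-points are the points $x\in Y(\bar k)$ with $F(x)=\theta x$. By (E), $Y'$ is smooth and geometrically connected of dimension $2r$. Its $\mathbb Q_\nu$-Betti numbers are bounded by its $\mathbb F_\nu$-Betti numbers, so they sum to at most $(2|\Gamma|)^{2r}$. Poincaré duality, the trace formula and Deligne's bound give
$$|Y'(k)|\ge q^{2r}-(2|\Gamma|)^{2r}q^{2r-1/2}>0.$$

A point of $Y'(k)$ is a triple $(L,\sigma,w_0)$ whose Frobenius conjugate is isomorphic to $(L,\sigma\circ\theta,w_0)$. Composing the conjugation with this isomorphism gives an automorphism $\Phi$ that satisfies (2) and fixes $w_0$. For the moment $w_0$ lies above $\infty$.

**Step 4: the second place.** The cover and its $\Gamma$-action have a model over some $\mathbb F_{q^i}$. Let $\Phi_*$ be the corresponding Frobenius automorphism of $L$, which commutes with $\Gamma$. The automorphism $(\sigma_\eta\Phi)^i\Phi_*^{-1}$ fixes $\bar k(t)$, so it lies in $\Gamma$. Hence $(\sigma_\eta\Phi)^{i|\Gamma|}=\Phi_*^{|\Gamma|}$. By Galois descent, $\sigma_\eta\Phi$ is the Frobenius of a model of the curve over $k$.

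By Riemann–Hurwitz, the genus $g_L$ satisfies
$$2g_L-2=(r-2)|\Gamma|. \tag{1}$$
By Weil's bound, $\sigma_\eta\Phi$ fixes at least $q+1-r|\Gamma|\sqrt q>(2r+1)|\Gamma|$ places. One of them, $w_1$, lies above a finite unbranched point, which is necessarily $k$-rational.

Finally, change the coordinate $t$ over $k$. Send the points below $w_0$ and $w_1$ to $0$ and $1$, and send a third unbranched rational point to $\infty$. ∎

## 4. Stabilizers and orbits

Set
$$\lambda=12n^3\lceil\log_2d\rceil,\quad r=2\lambda,\quad D=d+1,\quad N=3n+3,\quad R=(D+2N+2)(r+1).$$
Throughout Sections 4 and 5 assume
$$p>2^{9\lambda^2}. \tag{2}$$
Since $R\le2^{2\lambda}$ and $D^{N^2}\le2^{6\lambda}$, we have $p>RD^{N^2}$.

Let $f$ be a tuple over $k$ of degree at most $d$. Let $H\subseteq G$ be its stabilizer, $H^\circ$ the identity component, and $m=[H:H^\circ]$. By (B), $m\le d^{n^2}<p$.

**Lemma 5.** There is an $F$-stable subgroup $K\subseteq H$ of order at most $m^{2n+1}$ such that every $y\in O(f)(k)$ can be written as $y=f\circ h$ with $F(h)h^{-1}\in K$.

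*Proof.* Choose an $F$-stable Borel subgroup of $H^\circ$ and an $F$-stable maximal torus $T$ in it. Let $E\subseteq H$ be the normalizer of this pair. All such pairs are conjugate in $H^\circ$, so $E$ meets every component of $H$. Moreover $E\cap H^\circ=T\times U$, with $U$ unipotent and normal in $E$. Thus $\bar E=E/U$ is an extension of $\pi=H/H^\circ$ by $T$.

Write $T[j]$ for the $j$-torsion of $T$. Each of the projections
$$T\to T/T[m]\to T/T[m^2]$$
is isomorphic, as a map of $\pi$-modules, to the $m$-th power map on $T$. Each therefore induces zero on $H^i(\pi,-)$ for $i>0$.

Vanishing on $H^2$ shows that $T/T[m]$ has a complement in $\bar E/T[m]$. Vanishing on $H^1$ shows that any two such complements have $T$-conjugate images in $\bar E/T[m^2]$. Let $\bar K\subseteq\bar E$ be the preimage of one such image. It has order $m^{1+2\dim T}$ and maps onto $\pi$. Since $F(\bar K)$ arises in the same way, it is $T$-conjugate to $\bar K$.

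The derived series of $U$ is finite, and its factors are abelian of $p$-power exponent. Since $p\nmid|\bar K|$, the groups $H^1$ and $H^2$ of $\bar K$ with coefficients in these factors vanish. By induction along the series, $\bar K$ lifts isomorphically to a subgroup $K\subseteq E$, uniquely up to $U$-conjugacy.

It follows that $F(K)=x^{-1}Kx$ for some $x\in H^\circ$. By (C), write $x=u^{-1}F(u)$ with $u\in H^\circ$. Replace $K$ by $uKu^{-1}$. This group is $F$-stable and meets every component of $H$.

Now let $y=f\circ h$ have coefficients in $k$. Then $a_0=F(h)h^{-1}$ lies in $H$, so $H'=h^{-1}H^\circ h$ is $F$-stable. For $u\in H'$ we have $f\circ(hu)=y$ and
$$F(hu)(hu)^{-1}=a_0\,h\,F(u)u^{-1}h^{-1}.$$
By (C), this ranges over all of $a_0H^\circ$, which meets $K$. ∎

**Lemma 6.** Let $\rho(f)$ be the rank of the linear map $B\mapsto\delta_Bf$ on block-diagonal matrices. Then
$$0.9\,q^{\rho(f)}\le|O(f)(k)|\le1.1\,q^{\rho(f)}.$$

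*Proof.* This linear map is the differential of $g\mapsto f\circ g$ at the identity. By equivariance, the differential has constant rank on $G$. Hence $\rho(f)=\dim O(f)=\dim G-\dim H$ by (B).

The tuple $f\circ g$ has coefficients in $k$ exactly when $F(g)g^{-1}\in H$. For a component $aH^\circ$, let $C_a$ be the set of cosets $H^\circ g$ with $F(g)g^{-1}\in aH^\circ$. Each point of the orbit comes from $m$ cosets, so $|O(f)(k)|$ is the average of the $m$ numbers $|C_a|$.

Choose $h\in G$ with $F(h)h^{-1}=a$, and put $H'=h^{-1}H^\circ h$. The coset $H^\circ hu$ lies in $C_a$ exactly when $H'u$ is $F$-stable. By (C), every $F$-stable coset has a $k$-point, so
$$|C_a|=|G(k)|/|H'(k)|.$$
Both groups are connected of dimension at most $n^2$. The bounds in (C), together with (2), finish the proof. ∎

## 5. Short certificates for equivalence over $\bar k$

**Theorem 7.** Assume (2). A circuit for $f$ and a *certificate* determine, in deterministic polynomial time, a circuit for an *output* tuple over $k$. A certificate consists of $\mathrm{poly}(n,d)$ elements of $k$. Its *validity* can be tested in randomized polynomial time with exponentially small error. The outputs of valid certificates are exactly the elements of $O(f)(k)$.

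### 5.1 The certificate

We work with three copies of $f$. This lets us replace $K$ by a group generated by one class of involutions.

Let $\tilde V=\mathbb A^3\oplus V^3$, of dimension $N$, with coordinates $u=(s,v_1,v_2,v_3)$. Its blocks are $\mathbb A^3$ and the spaces $V_i^3$. Let $\tilde{\mathfrak g}$ be the algebra of block-diagonal matrices and $\tilde G$ its unit group. Define the tuple
$$\tilde f(u)=\Big(s_1+s_2+s_3,\ \ s_1s_2s_3,\ \ \sum_{j=1}^3s_jf(v_j)\Big),$$
whose last component is itself a tuple. It has degree at most $D$.

A **certificate** is a pair $\Delta\in k[t]$, $B\in\tilde{\mathfrak g}(k[t])$, both of degree at most $R$, with $\Delta(0)\Delta(1)\ne0$.

Since $p>R$, comparing coefficients determines a unique $\hat g\in\tilde{\mathfrak g}(k[t])$ of degree at most $R$ with
$$\hat g(0)=I,\qquad \Delta\hat g'\equiv\hat gB\pmod{t^R}.$$
Let $z(t,u)$ be $\tilde f(\hat g(t)u)$, truncated to degree at most $R$ in $t$. Write $z_*$ for its last component. The **output** is
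$$y(v)=z_*(1;\,e_1,v,0,0),\qquad e_1=(1,0,0).$$
The certificate is **valid** if the following polynomial identities hold.

- **(V1)** $\Delta\,\partial_tz=\delta_Bz$, where the gradient is taken in $u$.
- **(V2)** The first two components of $z(1,u)$ are $s_1+s_2+s_3$ and $s_1s_2s_3$.
- **(V3)** $z_*(1;\,e_1,v_1,v_2,v_3)=y(v_1)$.

Running the circuit for $\tilde f$ over $k[t]/(t^{R+1})$ gives a polynomial-size circuit for $z$, and hence for its derivatives. The identities have degree at most $2R+D$, so random evaluation tests them.

### 5.2 Soundness

**Lemma 8.** Let $z(t,u)$ be a tuple of degree at most $R$ in $t$ and at most $D$ in $u$. If (V1) holds and $\Delta(0)\Delta(1)\ne0$, then $z(1)\in z(0)\circ\tilde G$.

*Proof.* Solve $\Delta g'\equiv gB\pmod{t^{p-1}}$ with $g(0)=I$ and $\deg g<p$. This requires division only by $\Delta(0)$ and by $1,\dots,p-1$.

By the chain rule, $z(0)\circ g(t)$ satisfies (V1) modulo $t^{p-1}$. That equation and the initial value determine the first $p$ coefficients. Hence
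$$z(t)\equiv z(0)\circ g(t)\pmod{t^p}.$$

Let $Z$ be the closure of $z(0)\circ\tilde G$, which is also the closure of $z(0)\circ\tilde{\mathfrak g}$. By (B), it is defined by polynomials $Q$ of degree at most $D^{N^2}$. For each such $Q$, the polynomial $Q(z(t))$ is divisible by $t^p$ and has degree at most $RD^{N^2}<p$. It therefore vanishes, and $z(1)\in Z$.

Expanding at $t=1$ gives the reverse containment of orbit closures. An orbit is open in its closure, so the two orbits coincide. ∎

For a valid certificate, Lemma 8 gives $z(1)=\tilde f\circ\tilde g$ with $\tilde g\in\tilde G$. By (V2) and unique factorization, the $\mathrm{GL}_3$ block of $\tilde g$ is a permutation matrix. Then (V3) gives
$$f\circ\Lambda=y\circ\mathrm{pr}_1,$$
where $\Lambda:V^3\to V$ is a surjective block-preserving linear map.

In each block, the kernels of $\Lambda$ and $\mathrm{pr}_1$ have equal dimension, so they have a common complement. Restricting to these complements gives $y=f\circ g$ with $g\in G$. Thus $y\in O(f)(k)$.

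### 5.3 Completeness

Let $y\in O(f)(k)$. By Lemma 5, $y=f\circ h$ with $F(h)=ah$ and $a\in K$.

**The group.** For $i\ne j$ and $\kappa\in K$, define $\tau_{ij}(\kappa)\in\tilde G$ as follows. It swaps $s_i$ and $s_j$, replaces $(v_i,v_j)$ by $(\kappa v_j,\kappa^{-1}v_i)$, and fixes the remaining coordinates. It is an involution that stabilizes $\tilde f$.

Let $c$ be the set of these involutions, and let $\Gamma=\langle c\rangle\subseteq K^3\rtimes S_3$. The set $c$ is stable under $F$ and under conjugation by $K^3\rtimes S_3$.

If $\{i,j,l\}=\{1,2,3\}$, some element of $K^3$ conjugates the pair $\tau_{ij}(\kappa),\tau_{jl}(\kappa')$ to $\tau_{ij}(1),\tau_{jl}(1)$. The two involutions therefore generate a copy of $S_3$ and are conjugate in it. It follows that $c$ is a single conjugacy class of $\Gamma$. Also
$$|\Gamma|\le6d^{3n^2(2n+1)}\le2^\lambda,\qquad (2|\Gamma|)^{4r}\le2^{8\lambda(\lambda+1)}<p.$$

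The group $\Gamma$ contains
$$\eta=\tau_{12}(a^{-1})\tau_{12}(1)=\mathrm{diag}(I_3,a^{-1},a,I).$$
By (C), choose $h_2\in G$ with $F(h_2)=a^{-1}h_2$. Put $\tilde h=\mathrm{diag}(I_3,h,h_2,I)$. Then
$$\eta F(\tilde h)=\tilde h. \tag{3}$$
Apply Proposition 4 with $\theta=F|_\Gamma$ and this $\eta$, obtaining $L,\Phi,w_0,w_1$.

**An equivariant matrix.** Let $D_0,D_1,D_\infty$ be the fibres of $L$ above $0,1,\infty$. Each is reduced of degree $|\Gamma|$. Let $\mathcal E$ be the finite-dimensional space of matrices $g\in\tilde{\mathfrak g}(L)$ that have poles bounded by $(r+1)D_\infty$ and satisfy
$$\sigma_\gamma(g)=\gamma^{-1}g\qquad(\gamma\in\Gamma). \tag{4}$$
Here $\sigma_\gamma$ acts on the entries, and the right side is a matrix product.

We claim that the evaluation map
$$\mathcal E\to\tilde{\mathfrak g}(\bar k)^2,\qquad g\mapsto(g(w_0),g(w_1)),$$
is onto. By (1), the divisor $(r+1)D_\infty-D_0-D_1$ has degree greater than $2g_L-2$. By Riemann–Roch, functions with poles bounded by $(r+1)D_\infty$ take arbitrary values on $D_0+D_1$.

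Given $M_0,M_1$, choose a matrix $g_0$ of such functions with value $M_i$ at $w_i$ and value zero at the other points of both fibres. Then $\sum_\gamma\gamma\,\sigma_\gamma(g_0)$ satisfies (4). Since $\Gamma$ acts freely on these fibres, its value at $w_i$ is $M_i$. This proves the claim.

Since $\Phi\sigma_\gamma\Phi^{-1}=\sigma_{F(\gamma)}$, the map $\Phi$ acts bijectively and semilinearly on $\mathcal E$. Proposition 4(3) and equation (4) give
$$(\Phi g)(w_0)=F(g(w_0)),\qquad(\Phi g)(w_1)=\eta F(g(w_1)).$$
So evaluation intertwines $\Phi$ with $(M_0,M_1)\mapsto(F(M_0),\eta F(M_1))$. By (C), it is a surjection defined over $k$ for the resulting $k$-structures, and hence is onto on fixed vectors. By (3), the pair $(I,\tilde h)$ is fixed. We obtain $g\in\mathcal E$ with
$$\Phi g=g,\qquad g(w_0)=I,\qquad g(w_1)=\tilde h.$$

**Descent to $k[t]$.** The derivation $d/dt$ extends uniquely to $L$, and it commutes with $\Phi$ and with every $\sigma_\gamma$. Let $P$ be the monic polynomial of degree $2r$ that vanishes at the branch points. The branch locus is $\Phi$-stable, so $P\in k[t]$. Define
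$$\Delta=P\,(\det g)^2,\qquad B=\Delta\,g^{-1}g'=P\det(g)\,\mathrm{adj}(g)\,g',\qquad z^\sharp=\tilde f\circ g.$$

All three are fixed by $\Phi$. By (4), they are also fixed by every $\sigma_\gamma$, because $\gamma$ is a constant matrix that stabilizes $\tilde f$ and has determinant $\pm1$. So their coefficients lie in $k(t)$.

The matrix $g$ has no poles at finite places. There $g'$ can have only simple poles, at ramified places, and $P$ cancels them. So the coefficients lie in $k[t]$.

Above $\infty$, the entries of $g$ and $g'$ have poles of order at most $r+1$. Hence
$$\deg\Delta,\ \deg B\le2r+2N(r+1)\le R,\qquad \deg_tz^\sharp\le D(r+1)\le R.$$
Also $\Delta(0)\Delta(1)\ne0$, since $P(0)P(1)\neq0$ and both $g(w_i)$ are invertible. Thus $(\Delta,B)$ is a certificate.

We have $\Delta g'=gB$ and $g(w_0)=I$. Therefore $\hat g$ is the truncated Taylor series of $g$ at $w_0$, and so $z=z^\sharp$. The chain rule gives (V1). Finally,
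$$z(1)=\tilde f\circ\tilde h=\big(s_1+s_2+s_3,\ \ s_1s_2s_3,\ \ s_1y(v_1)+s_2f(h_2v_2)+s_3f(v_3)\big).$$
So (V2) and (V3) hold, and the output is $y$. This proves Theorem 7. ∎

## 6. Proof of Theorem 1

### 6.1 Good primes

Let $\ell$ denote the input size. A *reduction at $p$* is given by a ring homomorphism $\mathbb Z[\alpha]\to\overline{\mathbb F}_p$. We always exclude the primes that divide a denominator in the input.

**Lemma 9.** Let $\Sigma$ be a system of equations over $\mathbb Q(\alpha)$, given by circuits of total size $\ell$. For all but $2^{\mathrm{poly}(\ell)}$ primes $p$, every reduction at $p$ has the following properties.

1. If $\Sigma$ has no complex solution, its reduction has no solution over $\overline{\mathbb F}_p$.
2. If $\Sigma$ has a complex solution, the homomorphism extends to a ring containing the coordinates of some solution.

*Proof.* Replace $\alpha$ by a variable constrained by its minimal polynomial. Introduce a variable for each gate and clear denominators. This gives a quadratic system over ℤ of polynomial size. An automorphism of ℂ turns any solution of it into one where the new variable equals $\alpha$.

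Apply (A), and exclude the at most $\log_2a$ primes dividing $a$. Part 1 follows at once. Part 2 follows because a homomorphism to an algebraically closed field extends along integral ring extensions. ∎

**Lemma 10.** For all but $2^{\mathrm{poly}(\ell)}$ primes $p$, and every reduction at $p$, the tuples $f,y$ are equivalent over ℂ if and only if their reductions are equivalent over $\overline{\mathbb F}_p$.

*Proof.* We use a test-set argument of Heintz and Schnorr [HS]. Let $X$ be the set of complex block-diagonal matrices $g$ with $f\circ g=y$. We choose integer points $x_1,x_2,\dots$ and put
$$X_j=\{g: f(gx_i)=y(x_i)\text{ for all }i\le j\}.$$
We arrange that every component of $X_j$ not contained in $X$ has dimension at most $n^2-j$. This holds for $j=0$.

By (B), there are at most $d^{n^2}$ such components. On each, choose a point $g\notin X$ and a nonzero entry of $f\circ g-y$. The product of these polynomials has degree at most $d^{n^2+1}$. It is therefore nonzero at some $x_{j+1}\in\{0,\dots,d^{n^2+1}\}^n$. This choice lowers the dimensions as required.

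Thus $X=X_{n^2+1}$. Add the equation $gh=I$ in a new matrix of unknowns $h$. We obtain a system $\Sigma$ of polynomial size whose complex solutions are exactly the equivalences from $f$ to $y$. Only the existence of $\Sigma$ is needed.

Apply Lemma 9. An equivalence over $\overline{\mathbb F}_p$ solves the reduced system, so part 1 gives one direction. By part 2, if a complex equivalence exists, then for one of them the identities $f\circ g=y$ and $gh=I$ can be reduced. This gives the other direction. ∎

### 6.2 The protocols

Both protocols begin in the same way. Arthur chooses a random prime $p$ whose bit length is a sufficiently large polynomial in $\ell$. Then (2) holds. By Chebyshev's estimates, $p$ avoids the exceptions in Lemma 10 with probability at least $0.99$.

He factors the minimal polynomial of $\alpha$ modulo $p$, in randomized polynomial time. One irreducible factor defines a field $k=\mathbb F_q$ with $\log q\le\mathrm{poly}(\ell)$, and he reduces $f$ and $y$ to $k$. It remains to decide whether $O(f)=O(y)$.

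**Equivalence is in AM.** Merlin sends a certificate for $f$. Arthur tests that it is valid and that its output is $y$. This is correct by Theorem 7.

**Inequivalence is in AM.** Arthur chooses $J=4n^2+2$ random points of $k^n$. The *fingerprint* of a tuple is its list of values at these points. Two facts hold except with exponentially small probability.

First, the fingerprint is injective on each of the linear spaces $\{\delta_Bf\}$ and $\{\delta_By\}$. Indeed, these have dimension at most $n^2$, and each new point shrinks a nonzero kernel with probability at least $1-d/q$. Arthur can therefore compute $\rho(f)$ and $\rho(y)$ by linear algebra.

Second, the fingerprint is injective on $O(f)(k)\cup O(y)(k)$. By Lemma 6, this set contains at most $3q^{2n^2}$ unordered pairs. Each pair collides with probability at most $(d/q)^J\le q^{-J/2}$. So a collision has probability at most $3/q$.

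If $\rho(f)\ne\rho(y)$, the orbits have different dimensions and Arthur accepts.

Otherwise let $\rho$ be the common value. Let $S$ be the set of fingerprints of outputs of valid certificates for $f$ or for $y$. By Theorem 7, the members of $S$ have efficiently verifiable certificates, and
$$|S|=|O(f)(k)\cup O(y)(k)|.$$
Distinct orbits are disjoint, so Lemma 6 gives
$$|S|\le1.1\,q^\rho\ \text{ if }O(f)=O(y),\qquad |S|\ge1.8\,q^\rho\ \text{ if }O(f)\ne O(y).$$
Arthur and Merlin run the protocol (F) with $M=q^\rho$.

Both protocols use public coins and a constant number of rounds. By (F), Theorem 1 follows. ∎

## 7. Consequences

**Proof of Corollary 2.** Item 1 is the case of one block.

For item 2, regard each tensor as a multilinear form, and give each of its arguments a separate block. For every $i$, add one further copy of each of $V_i$ and $V_i^*$. Append to both tuples the pairings between all copies of $V_i$ and all copies of $V_i^*$. A block matrix preserves these pairings exactly when it acts by a single $g_i$ on all copies of $V_i$ and contragrediently on all copies of $V_i^*$. This is a reduction to Orbit Equality, valid over every field. Algebra isomorphism is the case $V^*\otimes V^*\otimes V$.

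For item 3 we use a known reduction [BDMWW, LW]. Real invariant polynomials separate the orbits of a compact group, and they extend to invariants of its complexification. So two points of a real representation are equivalent under the compact group exactly when they are equivalent under its complexification.

For unitary groups acting on a tensor space $X$, this reduces the question to the $G(\mathbb C)$-equivalence of $(x,\bar x)$ and $(y,\bar y)$ in $X\oplus X^*$. For real orthogonal groups, it reduces the question to complex orthogonal groups, which we enforce by appending the standard quadratic forms.

If one of these problems is NP-hard, then coNP ⊆ AM, and the polynomial hierarchy collapses to AM [BHZ]. ∎

**Proof of Theorem 3.** Let $x,y$ lie in a tensor representation $X$. A vector $\omega\in\mathbb Z^n$ defines a diagonal one-parameter subgroup of $G$. A point has an *$\omega$-limit* if its coordinates of negative weight vanish. The limit is then its part of weight zero.

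This depends only on the signs of $\dim X$ integer linear forms in $\omega$. By Cramer's rule, every feasible sign pattern is realized in a fixed set $W$ of vectors of polynomial bit length.

Each orbit closure contains a unique closed orbit, and two closures meet exactly when these closed orbits agree. Over a perfect field $k$, Kempf's theorem [Ke, Corollary 4.3] says that a $k$-point reaches that closed orbit as a limit under a one-parameter subgroup defined over $k$. Such a subgroup is $G(k)$-conjugate to a diagonal one. Hence the geometric orbit closures of $x,y\in X(k)$ meet if and only if:

> $(*)$ There are $\omega,\omega'\in W$ and $g,g'\in G(k)$ such that the $\omega$-limit of $gx$ and the $\omega'$-limit of $g'y$ exist and lie in one $G(\bar k)$-orbit.

Over an algebraically closed field, condition $(*)$ for fixed $\omega,\omega'$ is the solvability of a system of polynomial size. Apply Lemma 9 to these $2^{\mathrm{poly}(\ell)}$ systems. It shows that reduction preserves the answer for all but $2^{\mathrm{poly}(\ell)}$ primes.

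Arthur chooses $k$ as in Section 6.2. Merlin sends $\omega,\omega',g,g'$ as in $(*)$. He also sends a certificate from Theorem 7 that the two limits are equivalent over $\bar k$, using the encoding from Corollary 2. Arthur computes the limits and checks the certificate. ∎

**Scope.** Theorem 7 requires large characteristic. The results do not cover equivalence under $\mathrm{GL}_n(\mathbb R)$ or $\mathrm{GL}_n(\mathbb Q)$, and they do not place orbit closure intersection in coAM.

## References

- [AGS] R. Andrews, A. Garg, É. Schost, *Hilbert's Nullstellensatz is in the counting hierarchy*, arXiv:2602.17904.
- [AS] M. Agrawal, N. Saxena, *Equivalence of 𝔽-algebras and cubic forms*, STACS 2006.
- [BDMWW] P. Bürgisser, M. L. Doğan, V. Makam, M. Walter, A. Wigderson, *Polynomial time algorithms in invariant theory for torus actions*, CCC 2021.
- [BHZ] R. Boppana, J. Håstad, S. Zachos, *Does co-NP have short interactive proofs?*, Inform. Process. Lett. 25 (1987).
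- [BILPS] M. Bläser, C. Ikenmeyer, V. Lysikov, A. Pandey, F.-O. Schreyer, *On the orbit closure containment problem and slice rank of tensors*, SODA 2021.
- [BM] L. Babai, S. Moran, *Arthur–Merlin games*, J. Comput. System Sci. 36 (1988).
- [BMS] M. Beecken, J. Mittmann, N. Saxena, *Algebraic independence and blackbox identity testing*, Inform. Comput. 222 (2013).
- [BS] A. Borel, J.-P. Serre, *Théorèmes de finitude en cohomologie galoisienne*, Comment. Math. Helv. 39 (1964).
- [CEMQ] J. Chizewer, S. Everett, D. Mithal, Y. Qiao, *Random tensor isomorphism under orthogonal and unitary actions*, arXiv:2603.27128.
- [CGQTZ] Z. Chen, J. Grochow, Y. Qiao, G. Tang, C. Zhang, *On the complexity of isomorphism problems for tensors, groups, and polynomials III*, arXiv:2306.03135.
- [ER] *∃ℝ ⊆ CH*, arXiv:2610.10514, Theorem 8.
- [EVW] J. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).
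- [Fr] M. Fried, *Introduction to modular towers*, Contemp. Math. 186 (1995).
- [GQ] J. Grochow, Y. Qiao, *On the complexity of isomorphism problems for tensors, groups, and polynomials I*, SIAM J. Comput. 52 (2023).
- [GS] S. Goldwasser, M. Sipser, *Private coins versus public coins in interactive proof systems*, STOC 1986.
- [He] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields*, Theoret. Comput. Sci. 24 (1983).
- [HS] J. Heintz, C.-P. Schnorr, *Testing polynomials which are easy to compute*, STOC 1980.
- [Hu] T. Huffstutler, *Integral tensor isomorphism via cubic rings and lattice methods*, arXiv:2611.23186.
- [Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
- [Ko] P. Koiran, *Hilbert's Nullstellensatz is in the polynomial hierarchy*, J. Complexity 12 (1996).
- [KPS] T. Krick, L. M. Pardo, M. Sombra, *Sharp estimates for the arithmetic Nullstellensatz*, Duke Math. J. 109 (2001).
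- [KS] J. Kollár, E. Szabó, *Rationally connected varieties over finite fields*, Duke Math. J. 120 (2003).
- [La] S. Lang, *Algebraic groups over finite fields*, Amer. J. Math. 78 (1956).
- [LA] G. Lucchini Arteche, *Extensions of algebraic groups with finite quotient and nonabelian 2-cohomology*, J. Algebra 492 (2017).
- [LW] V. Lysikov, M. Walter, *Complexity theory of orbit closure intersection for tensors*, arXiv:2411.04639.
- [LWZ] Y. Liu, M. M. Wood, D. Zureick-Brown, *A predicted distribution for Galois groups of maximal unramified extensions*, Invent. Math. (2024), arXiv:1907.05002.
- [Ma] J. Mather, *Stability of $C^\infty$ mappings IV*, Publ. Math. IHÉS 37 (1969).
- [No] M. Nori, *On subgroups of $\mathrm{GL}_n(\mathbb F_p)$*, Invent. Math. 88 (1987).
- [Ro] J. M. Rojas, *Algebraic geometry over four rings and the frontier to tractability*, arXiv:math/0005204.
- [RW] M. Romagny, S. Wewers, *Hurwitz spaces*, Sémin. Congr. 13 (2006).
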